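\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Id}{\operatorname{Id}}
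\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[The weighted Hermite--Einstein flow]{The weighted Hermite--Einstein flow and optimal degenerations of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic vector bundle over a polarised manifold with a Killing potential determines a canonical solution of the exponentially weighted Hermite--Einstein equation. The bundle need be neither equivariant nor stable. It has a unique degeneration along the Killing field that minimises the weighted second Chern character, and the central fibre of this degeneration is weighted semistable. The weighted Yang--Mills flow converges, from any initial metric, to the weighted Hermite--Einstein connection on the polystable reflexive sheaf associated to this central fibre. On a compact K\"ahler--Ricci soliton, this determines the limit of the Hermitian Yang--Mills flow coupled to the shrinking K\"ahler--Ricci flow. For a constant potential it reduces to the Bando--Siu conjecture in the polarised case.
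\end{abstract}

\maketitle

\section{Introduction}

When a canonical metric fails to exist, one expects a geometric flow to produce the best substitute, and algebraic geometry to predict what that substitute is. For vector bundles this is the conjecture of Bando--Siu \cite{BS94}: the Yang--Mills flow converges to the double dual of the graded object of the Harder--Narasimhan--Seshadri filtration. Building on \cite{AB83, Don85, UY86}, it was proved in increasing generality in \cite{Das92, DW04, Jac15, Jac16, Sib15}. For Fano manifolds, the K\"ahler--Ricci flow converges to a K\"ahler--Ricci soliton on a variety obtained by a canonical two-step degeneration \cite{CSW18, DSz20, HanLi24, BLXZ23}. In that theory the symmetry of the soliton is not a hypothesis. It appears in the limit.

Hallam--Lahdili \cite{HL24} introduced the weighted Hermite--Einstein equation, which for exponential weights is the bundle counterpart of the soliton equation, and proved a Kobayashi--Hitchin correspondence for it. Hisamoto--Iwai \cite{HI26} have since developed weighted stability and Bogomolov--Gieseker inequalities for torsion-free sheaves. The equation involves a moment map on the bundle, so these works assume that the bundle is torus equivariant, which a general bundle is not. We show here that, for exponential weights, both the symmetry and the stability are created by a flow, and that \emph{every} bundle leads to a canonical weighted Hermite--Einstein sheaf.

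Let $X$ be a connected projective manifold of dimension $n\geq2$, and let $L$ be a Hermitian line bundle whose curvature $\omega=iF_L$ is K\"ahler. Let $f$ be a Killing potential, that is, a real function with holomorphic gradient, and put $\xi=J\nabla f$. The closure of the flow of $\xi$ may be a torus of any rank. Write $\phi_t$ for the flow of $\frac12\nabla f$, and $\omega_t=\phi_t^*\omega$. For an arbitrary holomorphic vector bundle $E$ on $X$, we study the equation
\begin{equation}\label{eq:flow}
h_t^{-1}\partial_th_t=-i\Lambda_{\omega_t}F_{h_t}.
\end{equation}
After pushing forward by $\phi_t$, the Chern connections of $h_t$ become a gradient flow $A(t)$ of the weighted Yang--Mills energy $\int_X|F_A|^2e^{-f}\omega^n$.

On the algebraic side, $\xi$ grades the section ring of $L$ by real weights. A \emph{$\xi$-degeneration} of $E$ is a compatible real filtration of $\bigoplus_kH^0(E\otimes L^k)$ whose graded module is finitely generated and torsion-free. This module defines a sheaf $\G$, the \emph{central fibre}, to which $\xi$ lifts. The weighted degree $\deg_\xi\G$ and the weighted second Chern character $\ch_2^\xi(\G)$ are therefore defined. Precise definitions are in Section \ref{sec:alg}.

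\begin{thm}\label{thm:alg}
Every holomorphic vector bundle $E$ has a unique $\xi$-degeneration whose central fibre $\G$ is weighted slope semistable of weighted degree zero. It is also the unique $\xi$-degeneration that minimises $\ch_2^\xi$ of the central fibre.
\end{thm}

We call this the \emph{optimal degeneration} of $E$, and write $\Gr(\G)$ for the direct sum of the double duals of the Jordan--H\"older factors of $\G$. Our main result is the following.

\begin{thm}\label{thm:main}
For any initial metric on $E$, the flow \eqref{eq:flow} exists for all $t\geq0$, and the following hold.
\begin{enumerate}
\item Every sequence $t_i\to\infty$ has a subsequence along which $A(t_i)$ converges smoothly modulo gauge, away from a closed set of finite $(2n-4)$-dimensional Hausdorff measure. The limit $A_\infty$ defines a reflexive sheaf $\E_\infty$ on $X$. The field $\xi$ lifts to $\E_\infty$, and $A_\infty$ is weighted Hermite--Einstein for the weight $e^{-f}$.
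\item There is an isomorphism $\E_\infty\cong\Gr(\G)$ compatible with the lifts of $\xi$. Up to gauge equivalence away from the singular sets, $A_\infty$ depends neither on the sequence nor on the initial metric.
\item The optimal degeneration is the filtration of $\bigoplus_kH^0(E\otimes L^k)$ by the exponential growth rates of $L^2$-norms along the flow.
\end{enumerate}
\end{thm}

If $\Ric(\omega)+i\partial\db f=\omega$, then $\omega_t$ is the normalised K\"ahler--Ricci flow. We thus obtain:

\begin{cor}\label{cor:soliton}
Let $(X,\omega,f)$ be a compact K\"ahler--Ricci soliton of dimension at least two, and let $E$ be any holomorphic vector bundle on $X$. The Hermitian Yang--Mills flow of $E$, coupled to the shrinking K\"ahler--Ricci flow of $\omega$, exists up to the extinction time. Its rescalings at that time have a unique limit in the sense of Theorem \ref{thm:main}, namely the weighted Hermite--Einstein connection on $\Gr(\G)$.
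\end{cor}

For $f=0$, Theorem \ref{thm:main} is the Bando--Siu conjecture on polarised manifolds. For equivariant $E$, it is the weighted form of that conjecture. In general the limit cannot be read off from a filtration of $E$ by subsheaves, and even a slope stable bundle need not be its own limit.

The strategy is modelled on the work of Chen--Sun on tangent cones of Hermitian Yang--Mills connections \cite{CS20, CS21} and of Chen--Sun--Wang \cite{CSW18}, both of which use the three-circle method of Donaldson--Sun \cite{DS17}. Comparing Uhlenbeck limits with limits in a Quot scheme is an idea of Greb--Sibley--Toma--Wentworth \cite{GSTW21}. The usual starting point for the Yang--Mills flow on a K\"ahler manifold is the maximum principle for $\Lambda F$, and this is lost when $\omega_t$ varies. We use instead the fact that squared norms of holomorphic sections remain subsolutions of a heat equation, with no curvature term from $E$.

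Theorem \ref{thm:alg} is a relative of Langton's theorem \cite{Lan75}, of Simpson's destabilising modifications \cite{Sim10}, and of the optimal algebraic tangent cones that Hada \cite{Had26} constructs along quasi-regular valuations. Those results concern discrete valuations. Here $\xi$ may be irrational, and existence comes from the flow.

We treat only exponential weights, polarised classes and self-similar families $\omega_t$. We do not identify the bubbling locus, the limiting energy or the rate of convergence.

\subsection*{Outline}
In Section \ref{sec:flow}, we prove long-time existence and rewrite the flow on the fixed manifold $(X,\omega)$.

In Section \ref{sec:alg}, we define $\xi$-degenerations and prove the uniqueness and minimising statements of Theorem \ref{thm:alg}.

In Section \ref{sec:limits}, we construct limits of the flow and show that they are weighted polystable.

In Section \ref{sec:growth}, we show that growth rates of sections define an optimal degeneration.

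In Section \ref{sec:identify}, we identify the limit, which completes the proofs.

In Section \ref{sec:examples}, we discuss examples and deduce Corollary \ref{cor:soliton}.

\section{The weighted Hermite--Einstein flow}\label{sec:flow}

In this section we fix conventions, solve \eqref{eq:flow}, and compute the evolution of holomorphic sections.

\subsection{Background}
Write $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ and $Z=g^{j\bar k}f_{\bar k}\partial_j$. Then $Z$ is holomorphic, $\nabla f=Z+\bar Z$ and $\xi=i(Z-\bar Z)$. Let $\nu$ be the probability measure proportional to $e^{-f}\omega^n$. Set
\[
\Delta=i\Lambda_\omega\partial\db,\qquad \Delta_fu=\Delta u-\tfrac12(\nabla f)u,
\]
so that $\Delta_f$ is self-adjoint on $L^2(\nu)$. For a Hermitian holomorphic bundle, write $K=i\Lambda_\omega F$. Every holomorphic section $s$ satisfies the Bochner formula
\begin{equation}\label{eq:bochner}
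\Delta_f|s|^2=|\nabla s|^2-\re\langle(K+\nabla_Z)s,s\rangle .
\end{equation}

A \emph{lift} of $\xi$ to a coherent sheaf is a $\C$-linear operator $D$ on local sections such that $D(us)=uDs-(Zu)s$. Lifts pass to tensor products, duals and determinants. On a Hermitian holomorphic bundle, a Hermitian endomorphism $\Psi$ with $\db\Psi=\iota_ZF$ defines a lift
\[
D=-(\nabla_Z+\Psi).
\]
In this case $\nabla_\xi+i\Psi$ generates holomorphic unitary automorphisms covering the flow of $\xi$. In the notation of \cite{HL24}, we have $f=\langle\mu,\xi\rangle$ and $\Psi=i\langle\Phi,\xi\rangle$, and the weight $v=e^{-\langle\mu,\xi\rangle}$ gives
\[
i\Lambda_{\omega,v}(F+\Phi)=e^{-f}(K-\Psi).
\]
The weighted Hermite--Einstein equation with constant zero is therefore $K=\Psi$. Adding a real constant to $D$ changes the constant in the equation, so this normalisation loses nothing.

On $L$ we take $\Psi=f$. The closure of the resulting one-parameter group of automorphisms of $L$ is a compact torus $\T$. The operator $D$ is self-adjoint on $R_k:=H^0(L^k)$, so the ring
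\[
R=\bigoplus_{k\geq0}R_k=\bigoplus_{k,w}R_{k,w}
\]
is bigraded by degree and eigenvalue. The eigenvalues generate a countable group $\Gamma\subset\R$, which we identify with the character group of $\T$. For $0\neq a\in R_k$, let $w(a)$ be the largest eigenvalue occurring in $a$. Replacing $L$ by a power only rescales time and all weights, so we assume that $R$ is generated in degree one.

\subsection{Long-time existence}
For a fixed K\"ahler metric the next result is due to Donaldson \cite{Don85}. Here a Calabi-type estimate replaces his bound on $\Lambda F$.

\begin{lemma}\label{lem:exist}
For any initial metric $h_0$, equation \eqref{eq:flow} has a unique smooth solution on $[0,\infty)$.
\end{lemma}

\begin{proof}
The equation is strictly parabolic, so it suffices to obtain estimates on a finite time interval. In this proof $\Delta$, $K$ and norms are taken with respect to $\omega_t$ and $h=h_t$.

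Apply the Bochner formula to the identity map from $(E,h_0)$ to $(E,h)$, and to its inverse. The terms containing $K$ cancel against $\partial_th$. Hence $u=\tr(h_0^{-1}h)+\tr(h^{-1}h_0)$ satisfies $(\partial_t-\Delta)u\leq Cu$, and $h$ is uniformly equivalent to $h_0$.

Let $\theta=\nabla^h-\nabla^{h_0}$. Then $F_{j\bar k}=F^0_{j\bar k}-\nabla_{\bar k}\theta_j$, where $F^0$ is the curvature of $h_0$. By the Bianchi identity,
\[
\partial_t\theta_j=-\nabla_jK=g^{l\bar k}\nabla_l\nabla_{\bar k}\theta_j-g^{l\bar k}\nabla_lF^0_{j\bar k}.
\]
The last term is $O(1+|\theta|)$. Differentiating the metric $h$ contributes $-\langle[K,\theta],\theta\rangle$ to $\partial_t|\theta|^2$. Commuting derivatives contributes the same term to $\Delta|\theta|^2$. The derivative and the Ricci curvature of $\omega_t$ contribute $O(|\theta|^2)$. Thus $(\partial_t-\Delta)|\theta|^2\leq C(1+|\theta|^2)$, and $\theta$ is bounded.

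In a holomorphic frame the equation reads $\partial_th-\Delta h=-g^{j\bar k}(\partial_{\bar k}h)h^{-1}(\partial_jh)$. The right-hand side is now bounded, so parabolic $L^p$ and Schauder estimates bound all derivatives of $h$.
\end{proof}

\subsection{The flow on a fixed manifold}
Give the pullback of $E$ to $X\times[0,\infty)$ the unitary connection that restricts to the Chern connection of $h_t$ on each slice and has $\nabla_t=\partial_t-\frac12K$. By the K\"ahler identities, its curvature satisfies
\[
F(\partial_t,\cdot)=\tfrac12(\db K-\partial K)=-\tfrac12d^*F.
\]
Push forward by $(y,t)\mapsto(\phi_t(y),t)$, and trivialise by parallel transport in the new time direction. That direction corresponds to $\partial_t-\frac12\nabla f$ in the old coordinates. We obtain integrable unitary connections $A(t)$ on a fixed Hermitian bundle over $(X,\omega)$. They define the holomorphic bundles $E_t\cong(\phi_t)_*E$, and they satisfy
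\begin{equation}\label{eq:ym}
\partial_tA=-\tfrac12\big(d_A^*F_A+\iota_{\nabla f}F_A\big),\qquad
\frac{d}{dt}\int_X|F_A|^2d\nu=-4\int_X|\partial_tA|^2d\nu .
\end{equation}

An integrable connection is stationary for \eqref{eq:ym} exactly when
\begin{equation}\label{eq:static}
\db K=\iota_ZF.
\end{equation}
This says that $\Psi=K$ defines a lift of $\xi$. \emph{A stationary connection is therefore automatically equivariant, and is weighted Hermite--Einstein.}

Put $M_k=H^0(E\otimes L^k)$ and $M=\bigoplus_{k\geq0}M_k$. We lift $\phi_t$ to $L$ so that the push-forward of $a\in R_k$ is $a(t)=e^{tD/2}a$. Each $s\in M_k$ then gives holomorphic sections $s(t)$ of $E_t\otimes L^k$, with $(as)(t)=a(t)s(t)$ and
\begin{equation}\label{eq:sections}
\partial_ts=-\tfrac12(\nabla_Z+K+kf)s .
\end{equation}
Here $K$ is the mean curvature of $A(t)$. Since $E_t\otimes L^k$ has mean curvature $K+kn$, formula \eqref{eq:bochner} gives
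\begin{equation}\label{eq:sub}
(\partial_t-\Delta_f)|s|^2=-|\nabla s|^2+k(n-f)|s|^2 .
\end{equation}
Write $N_s(t)=\int_X|s(t)|^2d\nu$. Comparison with the heat kernel of $\Delta_f$ yields, for $t\geq0$ and $\tau>0$,
\begin{equation}\label{eq:mean}
N_s(t+\tau)\leq e^{C_k\tau}N_s(t),\qquad \sup_X|s(t+\tau)|^2\leq C_{k,\tau}N_s(t).
\end{equation}
The constant $C_{k,\tau}$ is locally bounded in $\tau>0$.

\section{Degenerations and weighted stability}\label{sec:alg}

This section contains the algebraic part of the argument.

\subsection{Weighted Chern numbers}
A \emph{$\xi$-sheaf} is a coherent sheaf $\G$ with a lift $D$ that is diagonalisable, with real eigenvalues, on $H^0(\G\otimes L^k)$ for $k\gg0$. Equivalently, it is the sheaf of a finitely generated bigraded $R$-module. Subsheaves and morphisms of $\xi$-sheaves are always required to respect $D$. We write $\G[c]$ for $\G$ with the lift $D+c$. Grouping eigenvalues modulo $\Gamma$ gives a finite decomposition
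\begin{equation}\label{eq:cosets}
\G=\bigoplus_j\G_j[c_j],\qquad \G_j\text{ a }\T\text{-equivariant sheaf},\quad c_j\in\R .
\end{equation}

For a locally free $\xi$-sheaf with an invariant metric, write $D=-(\nabla_Z+\Psi)$ and set
\[
\ch_j^\xi(\G)=\frac{\int_X\frac1{j!}\tr(iF-\Psi)^j\wedge e^{\omega-f}}{\int_Xe^{\omega-f}},
\qquad \deg_\xi\G=\ch_1^\xi(\G)=\int_X\tr(K-\Psi)\,d\nu .
\]
Up to normalisation, these are the equivariant intersection numbers of \cite{Ino20, HL24}. They depend only on equivariant Chern classes and are additive in exact sequences. They therefore extend to all $\xi$-sheaves by equivariant locally free resolutions. We use the following properties.

\begin{enumerate}
\item[(P1)] We have $\deg_\xi\G=\deg_\xi\det\G$, and
\[
\deg_\xi\G[c]=\deg_\xi\G+c\rk\G,\qquad
\ch_2^\xi(\G[c])=\ch_2^\xi(\G)+c\deg_\xi\G+\tfrac12c^2\rk\G .
\]
\item[(P2)] A torsion $\xi$-sheaf has $\deg_\xi\geq0$, with equality exactly when its support has codimension at least two. Indeed, its determinant has an invariant section vanishing on the divisorial part of the support, and the Poincar\'e--Lelong formula applies.
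\item[(P3)] A $\xi$-line bundle has a smooth invariant metric with $K-\Psi$ constant, equal to its weighted degree. Indeed, multiplying the metric by $e^{-u}$ with $u$ invariant adds $\Delta_fu$ to $K-\Psi$.
\item[(P4)] There is a constant $c_0>0$ such that
\[
\tr\big(e^{D/k}\,|\,H^0(\G\otimes L^k)\big)=\rk\G\cdot\tr\big(e^{D/k}\,|\,R_k\big)+c_0(\deg_\xi\G)\,k^{n-1}+O(k^{n-2}).
\]
For equivariant bundles this is the expansion of the weighted Euler characteristic in \cite[Section 5.5]{HL24}. It extends by additivity and (P1). In particular, the bigraded Hilbert function of a module determines the rank and the weighted degree of its sheaf.
\end{enumerate}

A torsion-free $\xi$-sheaf of weighted degree zero is \emph{semistable} if all its subsheaves have $\deg_\xi\leq0$. It is \emph{stable} if moreover its non-zero subsheaves of smaller rank have $\deg_\xi<0$. From now on, ``semistable'' includes the condition of degree zero. By \eqref{eq:cosets}, a stable $\xi$-sheaf is a shift of a $\T$-equivariant sheaf that is weighted slope stable as in \cite{HL24}.

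As for ordinary slopes, (P2) implies that semistable $\xi$-sheaves form an abelian category of finite length, once we work modulo sheaves supported in codimension at least two. Its simple objects are the stable sheaves. We let $\Gr(\G)$ be the direct sum of the double duals of the Jordan--H\"older factors of $\G$ in this category.

\subsection{Degenerations}

\begin{defn}\label{def:deg}
A \emph{$\xi$-degeneration} of $E$ is a function $\lambda:\bigsqcup_k(M_k\setminus0)\to\R$ such that:
\begin{enumerate}
\item each $M_k^{\leq p}:=\{s\in M_k:\lambda(s)\leq p\}\cup\{0\}$ is a linear subspace;
\item $\lambda(as)=w(a)+\lambda(s)$ for all non-zero $a\in R_l$ and $s\in M_k$;
\item the bigraded $R$-module $\gr_\lambda M=\bigoplus_{k,p}M_k^{\leq p}/M_k^{<p}$ is finitely generated.
\end{enumerate}
The \emph{central fibre} $\G_\lambda$ is the $\xi$-sheaf of $\gr_\lambda M$. The degeneration is \emph{optimal} if $\G_\lambda$ is semistable.
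\end{defn}

By (2), the module $\gr_\lambda M$ is torsion-free. The central fibre has the same Hilbert polynomial as $E$.

\begin{prop}\label{prop:min}
If $\lambda$ is optimal and $\lambda'$ is any other $\xi$-degeneration, then $\ch_2^\xi(\G_{\lambda'})>\ch_2^\xi(\G_\lambda)$. In particular, there is at most one optimal degeneration.
\end{prop}

\begin{proof}
For $c\in\R$, let $U_{\leq c}\subset\gr_\lambda M$ be spanned by the classes of those $s$ with $\lambda'(s)-\lambda(s)\leq c$. Let $U'_{\geq c}\subset\gr_{\lambda'}M$ be spanned by the classes of those $s$ with $\lambda'(s)-\lambda(s)\geq c$. These are submodules. The two orders of taking the graded object of a pair of filtrations give the same result, so
\[
U'_{\geq c}/U'_{>c}\cong Q_c[c],\qquad\text{where }Q_c:=U_{\leq c}/U_{<c}.
\]
Only finitely many $Q_c$ are non-zero. Otherwise there would be a strictly monotone sequence of such $c$, and hence a strictly increasing chain of submodules in one of the two finitely generated modules.

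Let these values be $c_1<\dots<c_m$, and let $r_j$ and $d_j$ be the rank and weighted degree of $Q_{c_j}$. By (P1),
\[
\ch_2^\xi(\G_{\lambda'})-\ch_2^\xi(\G_\lambda)=\sum_jc_jd_j+\tfrac12\sum_jc_j^2r_j .
\]
Semistability gives $d_1+\dots+d_j\leq0$, with equality for $j=m$. Hence
\[
\sum_jc_jd_j=-\sum_{j<m}(c_{j+1}-c_j)(d_1+\dots+d_j)\geq0 .
\]
Finally, $Q_{c_1}$ and $Q_{c_m}[c_m]$ are non-zero submodules of torsion-free modules, so $r_1,r_m>0$. The difference is thus positive unless $c_1=c_m=0$, which means that $\lambda=\lambda'$.
\end{proof}

\subsection{Isotrivial limits}
The next lemma is a version of Langton's separatedness argument \cite{Lan75}.

\begin{lemma}\label{lem:quot}
Let $V$ be a finite-dimensional $\R$-graded vector space, and let $H$ be its group of graded automorphisms. Let $\G$ and $\G'$ be semistable quotients of the $\xi$-sheaf $V\otimes L^{-k_0}$. If $[\G']$ lies in the closure of the $H$-orbit of $[\G]$ in the Quot scheme, then $\Gr(\G)\cong\Gr(\G')$.
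\end{lemma}

\begin{proof}
Let $\pi:V\otimes L^{-k_0}\to\G$ be the quotient map. By curve selection, there is $g\in H(\C(\!(\tau)\!))$ such that $[\pi\circ g]$ specialises to $[\G']$ at $\tau=0$. Inside $\G\otimes\C(\!(\tau)\!)$, consider $\A=\G\otimes\C[[\tau]]$ and the image $\A'$ of $V\otimes L^{-k_0}\otimes\C[[\tau]]$ under $\pi\circ g$. Both are $D$-invariant and flat over $\C[[\tau]]$, with special fibres $\G$ and $\G'$. Moreover $\tau^m\A\subset\A'\subset\tau^{-m}\A$ for some $m$.

Let $\mathcal F^j\subset\G$ be the image of $\A\cap\tau^j\A'$, and let $\mathcal F'_j\subset\G'$ be the image of $\tau^{-j}\A\cap\A'$. These are finite filtrations, respectively decreasing and increasing, and
\[
\mathcal F^j/\mathcal F^{j+1}\cong\frac{\A\cap\tau^j\A'}{(\tau\A\cap\tau^j\A')+(\A\cap\tau^{j+1}\A')}\cong\mathcal F'_j/\mathcal F'_{j-1}.
\]
It follows that $\deg_\xi\mathcal F^j+\deg_\xi\mathcal F'_{j-1}=\deg_\xi\G=0$. Both terms are non-positive, so both vanish. The two filtrations therefore lie in the category of semistable sheaves, and they have the same quotients. Hence $\G$ and $\G'$ have the same Jordan--H\"older factors.
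\end{proof}

\section{Limits of the flow}\label{sec:limits}

We now extract limits of $A(t)$ and determine their structure.

\subsection{Compactness}
We use the $\varepsilon$-regularity theorem of Hong--Tian \cite{HT04}; see also \cite{Wal23}. For a smooth Yang--Mills flow on a compact Riemannian $m$-manifold, defined for all $t\geq0$, there are $\varepsilon_0,\rho_0>0$ with the following property. If $t\geq1$, $\rho<\rho_0$ and
\[
\rho^{2-m}\int_{t-\rho^2}^{t+\rho^2}\int_{B_\rho(x)}|F|^2\leq\varepsilon_0,
\]
then $F$ and its covariant derivatives are bounded on a smaller parabolic neighbourhood of $(x,t)$. The bounds and the size of the neighbourhood depend on $\rho$, but not on $(x,t)$.

\begin{prop}\label{prop:compact}
Let $t_i\to\infty$. After passing to a subsequence, there are a closed set $\Sigma\subset X$ with $\cH^{2n-4}(\Sigma)<\infty$ and an integrable unitary connection $A_\infty$ over $X\setminus\Sigma$ with the following properties. In gauges independent of $\tau$, the connections $A(t_i+\tau)$ converge to $A_\infty$ smoothly on compact subsets of $(X\setminus\Sigma)\times\R$. The curvature of $A_\infty$ is square integrable and satisfies \eqref{eq:static}.
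\end{prop}

\begin{proof}
On $X\times S^1$ with the warped metric $g+e^{-2f}d\vartheta^2$, the pullback of $A(2t)$ solves the ordinary Yang--Mills flow. So $\varepsilon$-regularity holds for \eqref{eq:ym}, with $m=2n$ and different constants.

By \eqref{eq:ym}, the energy is bounded and $\int_0^\infty\|\partial_tA\|_{L^2}^2dt<\infty$. Pass to a subsequence such that $|F_{A(t_i)}|^2\nu$ converges weakly to a measure $\mathfrak m$. For a smooth function $\eta$,
\[
\Big|\frac d{dt}\int_X\eta|F|^2d\nu\Big|\leq C_\eta\big(\|\partial_tA\|_{L^2}^2+\|\partial_tA\|_{L^2}\big).
\]
Hence $|F_{A(t_i+\tau)}|^2\nu\to\mathfrak m$, uniformly for $\tau$ in bounded intervals.

For small $\varepsilon_1>0$, let $\Sigma$ be the set of $x$ such that $\mathfrak m(\overline{B_\rho(x)})\geq\varepsilon_1\rho^{2n-4}$ for all $\rho<\rho_0$. This set is closed, and it has finite $\cH^{2n-4}$-measure by the Vitali covering lemma. On compact subsets of $(X\setminus\Sigma)\times\R$, $\varepsilon$-regularity bounds the curvature of $A(t_i+\tau)$ and all its derivatives. Uhlenbeck's gauge fixing then gives a smooth subsequential limit of $A(t_i)$. On these sets $\partial_tA(t_i+\tau)$ tends to zero in $L^2$ and has bounded derivatives, so it tends to zero smoothly. The limit is thus independent of $\tau$ and stationary. Its energy is finite by Fatou's lemma.
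\end{proof}

Since the limit does not depend on $\tau$, it suffices to consider integer sequences $t_i$. We call $A_\infty$ a \emph{limit} of the flow.

\subsection{Sections of a limit}
Let $\Sigma$ be closed with $\cH^{2n-4}(\Sigma)<\infty$. Let $W$ be a Hermitian holomorphic bundle over $X\setminus\Sigma$ with square integrable curvature. By \cite[Theorem 2]{BS94}, $W$ extends to a reflexive sheaf on $X$, and $\log^+|s|\in W^{1,2}_{\mathrm{loc}}$ for every local section $s$ of the extension. Holomorphic sections extend across $\Sigma$ by \cite{Shi68}. Thus $H^0(X\setminus\Sigma,W)$ is finite-dimensional, and any lift of $\xi$ extends to the reflexive sheaf.

The set $X\setminus\Sigma$ is connected, and $\Sigma$ has zero capacity. We fix $\eta_j\in C_c^\infty(X\setminus\Sigma)$ with $0\leq\eta_j\leq1$, $\eta_j\to1$ almost everywhere, and $\|\nabla\eta_j\|_{L^2}\to0$.

\begin{lemma}\label{lem:bounded}
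Suppose that $D=-(\nabla_Z+K_W-b)$ is a lift of $\xi$ to $W$, where $b$ is a smooth real function on $X$.
\begin{enumerate}
\item Every $s\in H^0(X\setminus\Sigma,W)$ is bounded, and $D$ is self-adjoint on this space for the inner product of $L^2(\nu)$.
\item If $b$ is constant and $Ds=0$ for some $s\neq0$ in this space, then $b\geq0$. If $b=0$, then $s$ is parallel.
\end{enumerate}
\end{lemma}

\begin{proof}
On $X\setminus\Sigma$, formula \eqref{eq:bochner} becomes
\begin{equation}\label{eq:limitbochner}
\Delta_f|s|^2=|\nabla s|^2+\re\langle Ds,s\rangle-b|s|^2 .
\end{equation}
Regard a basis of $H^0(X\setminus\Sigma,W)$ as a single section $\mathbf s$ of $W^{\oplus N}$. As $D$ acts on the basis by a constant matrix, $|D\mathbf s|\leq C|\mathbf s|$. By \eqref{eq:limitbochner} and the Cauchy--Schwarz inequality, $\Delta_f\log^+|\mathbf s|\geq-C$ weakly on $X\setminus\Sigma$. The function $\log^+|\mathbf s|$ lies in $W^{1,2}(X)$, so multiplying test functions by $\eta_j$ extends the inequality across $\Sigma$. The mean value inequality now shows that $\mathbf s$ is bounded.

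For holomorphic $s$ and $s'$ we have
\[
\xi\langle s,s'\rangle=-i\big(\langle Ds,s'\rangle-\langle s,Ds'\rangle\big).
\]
The field $\xi$ preserves $\nu$. Integrating against $\eta_j\nu$ and letting $j\to\infty$ proves self-adjointness.

For (2), integrate \eqref{eq:limitbochner} against $\eta_j^2\nu$. Since $s$ is bounded,
\[
\Big|\int_X\eta_j^2\big(|\nabla s|^2-b|s|^2\big)d\nu\Big|\leq C\|\eta_j\nabla s\|_{L^2}\|\nabla\eta_j\|_{L^2}.
\]
This first shows that $\nabla s\in L^2$, and then that $\int|\nabla s|^2d\nu=b\int|s|^2d\nu$.
\end{proof}

Let $\E_\infty$ be the reflexive sheaf defined by a limit $A_\infty$, with the lift $D=-(\nabla_Z+K)$ provided by \eqref{eq:static}. Applying Lemma \ref{lem:bounded} to $\E_\infty\otimes L^k$, with $b=k(n-f)$, shows that $\E_\infty$ is a $\xi$-sheaf. We write
\[
B=\bigoplus_{k\geq0}H^0(\E_\infty\otimes L^k)=\bigoplus_{k,p}B_{k,p}
\]
for its bigraded module of sections, which is finitely generated and torsion-free.

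\subsection{Polystability}
Let $r=\rk E$, and put
\[
\mathfrak S=\Big\{\gamma-\tfrac1\rho\deg_\xi\mathcal N:\ \gamma\in\Gamma,\ 1\leq\rho\leq r,\ \mathcal N\text{ a }\T\text{-equivariant line bundle}\Big\}.
\]
This set is countable, because $\deg_\xi\mathcal N$ depends only on a class in $H^2_\T(X;\mathbb Z)$. It does not depend on the limit.

\begin{prop}\label{prop:polystable}
Every limit has the following properties.
\begin{enumerate}
\item $\E_\infty$ is a direct sum of stable $\xi$-sheaves of weighted degree zero.
\item $c_1(\E_\infty)\cdot L^{n-1}=c_1(E)\cdot L^{n-1}$.
\item If $B_{k,p}\neq0$, then $p\in\mathfrak S$.
\end{enumerate}
Moreover, two limits with isomorphic $\xi$-sheaves are gauge equivalent away from the union of their singular sets.
\end{prop}

\begin{proof}
Let $\cS\subset\E_\infty$ be a $\xi$-subsheaf of rank $\rho>0$, and give $\det\cS$ the metric of (P3). The inclusion defines a non-zero holomorphic section $\sigma$ of $W=\Lambda^\rho\E_\infty\otimes(\det\cS)^{-1}$ over $X\setminus\Sigma$, with $D\sigma=0$. The lift on $W$ has the form required in Lemma \ref{lem:bounded}, with $b=-\deg_\xi\cS$. Thus $\deg_\xi\cS\leq0$, and $\sigma$ is parallel if equality holds.

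For $\cS=\E_\infty$, the same argument applies to $\sigma^{-1}$. So $\deg_\xi\E_\infty=0$, and $\E_\infty$ is semistable. If $\cS$ is saturated of degree zero, it is a parallel subbundle over $X\setminus\Sigma$. Its orthogonal complement is then holomorphic, and is $D$-invariant because $K$ preserves a parallel splitting. The splitting extends over $\Sigma$ by reflexivity. Induction on the rank proves (1).

Since $\sigma$ is parallel for $\cS=\E_\infty$, the limit metric on $\det\E_\infty$ extends smoothly to $X$. Hence $\int_X\tr K\,\omega^n$ computes $c_1(\E_\infty)\cdot L^{n-1}$. The traces of the mean curvatures of $A(t_i)$ are bounded in $L^2$ and converge almost everywhere, so their integrals converge. This proves (2).

In the decomposition \eqref{eq:cosets} of $\E_\infty$, each summand $\G_j[c_j]$ has degree zero by semistability. So $c_j=-\deg_\xi(\det\G_j)/\rk\G_j$, which gives (3).

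Finally, an isomorphism of $\xi$-sheaves between two limits is a section of $\Hom(\E_\infty,\E_\infty')$ annihilated by $D$. It is parallel by Lemma \ref{lem:bounded} with $b=0$. The unitary factor in its polar decomposition is a gauge equivalence.
\end{proof}

\section{Growth of holomorphic sections}\label{sec:growth}

In this section we construct the optimal degeneration from the flow.

Fix a sequence as in Proposition \ref{prop:compact}. We say that holomorphic sections of $E_{t_i}\otimes L^k$ \emph{converge} if they are uniformly bounded and converge smoothly on compact subsets of $X\setminus\Sigma$, in the chosen gauges. The limit lies in $B_k$. By dominated convergence, $L^2$ inner products pass to the limit.

Suppose that $s_i\in M_k$ and that $N_{s_i}(t_i+\tau_0)$ is bounded. By \eqref{eq:mean}, interior estimates for $\db$, and \eqref{eq:sections}, a subsequence of $s_i(t_i+\tau)$ converges for all $\tau>\tau_0$. The limit solves $\partial_\tau s=\frac12Ds$ in $B_k$. As $D$ is self-adjoint, its squared norm has the form
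\begin{equation}\label{eq:exp}
N(\tau)=\sum_{p\in\mathfrak S}\|b_p\|^2e^{p\tau},\qquad b_p\in B_{k,p},
\end{equation}
where the sum is finite.

\subsection{Growth rates}
For $0\neq s\in M_k$, put $\rho_s(t)=\log\big(N_s(t+1)/N_s(t)\big)$.

\begin{lemma}\label{lem:three}
For each $k$ and each $\alpha\notin\mathfrak S$, there is $T_{k,\alpha}$ such that for all $t\geq T_{k,\alpha}$ and $0\neq s\in M_k$,
\[
\rho_s(t)\geq\alpha\quad\Longrightarrow\quad\rho_s(t+1)>\alpha .
\]
\end{lemma}

\begin{proof}
Otherwise there are $t_i\to\infty$ and $s_i\in M_k$ with
\[
N_{s_i}(t_i)\leq e^{-\alpha},\qquad N_{s_i}(t_i+1)=1,\qquad N_{s_i}(t_i+2)\leq e^{\alpha}.
\]
Pass to a limit \eqref{eq:exp}. Then $N(1)=1$ and $N(2)\leq e^\alpha$. By \eqref{eq:mean} we also have $N(\tau)\leq e^{C_k\tau-\alpha}$ for $\tau>0$, so $N(0)\leq e^{-\alpha}$. Equality therefore holds in the Cauchy--Schwarz inequality $N(1)^2\leq N(0)N(2)$. It follows that a single exponent $p$ occurs, and that $p=\alpha$. This contradicts $\alpha\notin\mathfrak S$.
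\end{proof}

\begin{lemma}\label{lem:rate}
For $0\neq s\in M_k$, the limit
\begin{equation}\label{eq:lambda}
\lambda(s):=\lim_{t\to\infty}\frac1t\log N_s(t)=\lim_{m\to\infty}\rho_s(m)\qquad(m\in\mathbb N)
\end{equation}
exists and is finite. Suppose that $\lambda$ takes a single value $p$ on $U\setminus0$, where $U\subset M_k$ is a subspace. Then:
\begin{enumerate}
\item $\rho_s(m)\to p$ uniformly for $s\in U\setminus0$;
\item if $m_i\to\infty$ is an integer sequence defining a limit of the flow, and $s_i\in U$ satisfy $N_{s_i}(m_i)=1$, then a subsequence of $s_i(m_i)$ converges to a unit vector in $B_{k,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence $\rho_s(m)$ is bounded above by \eqref{eq:mean}. If $\limsup\rho_s(m)>\alpha$ with $\alpha\notin\mathfrak S$, then $\rho_s(m)>\alpha$ for all large $m$, by Lemma \ref{lem:three}. Such $\alpha$ are dense, so $\rho_s(m)$ converges in $[-\infty,\infty)$. The first inequality of \eqref{eq:mean} shows that the limit over real $t$ in \eqref{eq:lambda} exists and has the same value.

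To exclude $-\infty$, choose $s^*\in H^0(E^*\otimes L^l)$ whose pairing $a\in R_{k+l}$ with $s$ is non-zero. The dual metrics solve the flow on $E^*$, so $\sup_X|s^*(t)|\leq Ce^{Ct}$ by \eqref{eq:sub}. On the other hand, $a(t)=e^{tD/2}a$ has $L^2$-norm at least $ce^{-Ct}$. As $|a(t)|\leq|s(t)||s^*(t)|$, the number $\lambda(s)$ is finite.

For (1), let $\alpha\notin\mathfrak S$. If $\alpha>p$, then $\rho_s(m)<\alpha$ for all $m\geq T_{k,\alpha}$, since otherwise $\lambda(s)\geq\alpha$. If $\alpha<p$, consider the sets $\{[s]\in\mathbb P(U):\rho_s(m)>\alpha\}$ for $m\geq T_{k,\alpha}$. They are open, they increase with $m$, and they cover the compact space $\mathbb P(U)$. So one of them is all of $\mathbb P(U)$.

For (2), part (1) bounds $N_{s_i}(m_i-1)$, so we obtain a limit \eqref{eq:exp} on $\tau>-1$. It satisfies $N(0)=1$, $N(1)=e^p$ and $N(2)=e^{2p}$. Hence only the exponent $p$ occurs.
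\end{proof}

The function $\lambda$ clearly satisfies condition (1) of Definition \ref{def:deg}, so it takes finitely many values on each $M_k$. It also satisfies condition (2). Indeed, if $0\neq a\in R_{l,w}$, then $(as)(t)=e^{wt/2}a\cdot s(t)$. A normalised subsequence of $s(m)$ converges to some $b\neq0$, and $ab\neq0$, so $\lambda(as)=w+\lambda(s)$. For general $a$, the eigencomponents of $a$ give terms with distinct growth rates, and the largest one dominates.

Thus $G:=\gr_\lambda M$ is a torsion-free bigraded $R$-module. We must show that it is finitely generated and semistable.

\subsection{Limits of submodules}
Choose linear splittings $G_{k,p}\to M_k^{\leq p}$, written $\sigma\mapsto\tilde\sigma$, and an inner product on each $G_{k,p}$. For $m\in\mathbb N$, define
\[
I_m:G_{k,p}\to H^0(E_m\otimes L^k),\qquad I_m\sigma=e^{-pm/2}\,\tilde\sigma(m).
\]
By Lemma \ref{lem:rate}(1), uniformly for $\sigma\in G_{k,p}$,
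\begin{equation}\label{eq:subexp}
\|I_m\sigma\|_{L^2}=e^{o(m)}|\sigma|.
\end{equation}
For $a\in R_{l,w}$, the difference $\widetilde{a\sigma}-a\tilde\sigma$ depends linearly on $\sigma$ and lies in $M_{k+l}^{<p+w}$. There is therefore $\delta>0$, depending on $k,p,l,w$, such that
\begin{equation}\label{eq:almost}
\|I_m(a\sigma)-aI_m\sigma\|_{L^2}\leq Ce^{-\delta m}|a||\sigma| .
\end{equation}
The point is that the error in \eqref{eq:almost} is exponentially small, while the distortion in \eqref{eq:subexp} is subexponential.

Fix an integer sequence $m_i$ defining a limit, and let $S\subset G$ be a bigraded submodule. By Lemma \ref{lem:rate}(2) and a diagonal argument, we may pass to a subsequence along which orthonormal bases of $I_{m_i}(S_{k,p})$ converge, for all $k$ and $p$. Their limits are orthonormal, and span subspaces $S'_{k,p}\subset B_{k,p}$.

\begin{lemma}\label{lem:limitmodule}
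The space $S'=\bigoplus S'_{k,p}$ is a finitely generated submodule of $B$, with the same bigraded Hilbert function as $S$.
\end{lemma}

\begin{proof}
The dimensions agree by construction, and $S'_{k,p}$ is the set of all limits of sequences $I_{m_i}\sigma_i$ with $\sigma_i\in S_{k,p}$. If $I_{m_i}\sigma_i\to b$, then $|\sigma_i|\leq e^{o(m_i)}$ by \eqref{eq:subexp}. So \eqref{eq:almost} gives $I_{m_i}(a\sigma_i)\to ab$ for $a\in R_{l,w}$. Hence $S'$ is a submodule. It is finitely generated because $B$ is.
\end{proof}

Taking $S=G$ gives a submodule $G'\subset B$. Its sheaf $\G'\subset\E_\infty$ has the Hilbert polynomial of $E$. By Proposition \ref{prop:polystable}(2), the sheaves $\G'$ and $\E_\infty$ have the same rank and the same ordinary degree. Consequently
\begin{equation}\label{eq:codim}
\G'=\E_\infty\quad\text{outside a set of codimension at least two.}
\end{equation}
In particular, $\G'$ is semistable and $\Gr(\G')\cong\E_\infty$.

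\subsection{Existence of the optimal degeneration}

\begin{prop}\label{prop:optimal}
The function $\lambda$ of \eqref{eq:lambda} is an optimal degeneration of $E$.
\end{prop}

\begin{proof}
We first prove finite generation. Choose $k$ such that $G'_k$ generates a module of rank $r$, and let $S\subset G$ be generated by $G_k$. The limit $S'$ contains $G_k'$, so it has rank $r$. By Lemma \ref{lem:limitmodule}, $S$ has rank $r$ too. We may thus choose bihomogeneous elements $\sigma_1,\dots,\sigma_r\in G_k$ that are linearly independent over $R$. Put $s_j=\tilde\sigma_j$.

Let $a_1,\dots,a_r\in R_l$ be not all zero, and let $\hat a_j$ be the eigencomponent of $a_j$ of largest weight. Sum $\hat a_j\sigma_j$ over those $j$ for which $w(a_j)+\lambda(s_j)$ is maximal. The result is non-zero, so it is the class of $\sum_ja_js_j$ in $G$. It follows that the $s_j$ are independent over $R$, and that every non-zero homogeneous element of $\sum_jRs_j$ has its class in $\sum_jR\sigma_j$.

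The module $M$ is finitely generated of rank $r$, so $aM\subset\sum_jRs_j$ for some non-zero homogeneous $a\in R$. Hence $\hat a\,G\subset\sum_jR\sigma_j$. Multiplication by $\hat a$ is injective and $R$ is Noetherian, so $G$ is finitely generated.

Let $\G$ be the sheaf of $G$. Every $\xi$-subsheaf $\cS\subset\G$ comes from a bigraded submodule $S\subset G$. After passing to a further subsequence, let $\cS'\subset\E_\infty$ be the sheaf of $S'$. By Lemma \ref{lem:limitmodule}, (P4) and Proposition \ref{prop:polystable}(1),
\[
\deg_\xi\cS=\deg_\xi\cS'\leq0 .
\]
For $\cS=\G$, equality holds by \eqref{eq:codim}. So $\G$ is semistable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Run the flow from any initial metric, and combine Propositions \ref{prop:optimal} and \ref{prop:min}.
\end{proof}

\section{Identification of the limit}\label{sec:identify}

It remains to compare the central fibre $\G$ with the sheaf $\G'$ obtained along a given sequence.

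\begin{prop}\label{prop:identify}
Every limit of the flow satisfies $\E_\infty\cong\Gr(\G)$ as $\xi$-sheaves.
\end{prop}

\begin{proof}
Choose $k_0$ so large that the truncations $G_{\geq k_0}$ and $G'_{\geq k_0}$ are generated in degree $k_0$. Put $V=G_{k_0}$ and $H=\prod_pGL(G_{k_0,p})$. Choose $g_i\in H$ such that $I_{m_i}\circ g_i$ is an isometry onto its image on each $G_{k_0,p}$. By \eqref{eq:subexp}, $|g_i|\leq e^{o(m_i)}$. Along a subsequence, $I_{m_i}\circ g_i$ converges to a graded isomorphism $J:V\to G'_{k_0}$.

Let $P=R\otimes V$, with $V$ placed in degree $k_0$. Define surjections
\[
\pi_i:P\to G_{\geq k_0},\quad a\otimes\sigma\mapsto a\,g_i\sigma,
\qquad\qquad
\pi':P\to G'_{\geq k_0},\quad a\otimes\sigma\mapsto a\,J\sigma .
\]
By \eqref{eq:almost} and the bound on $g_i$, we have $I_{m_i}(\pi_ix_i)\to\pi'x$ whenever $x_i\to x$ in $P_{k,p}$. So every limit point of the subspaces $\ker\pi_i\cap P_{k,p}$ is contained in $\ker\pi'\cap P_{k,p}$. The dimensions agree, since $G$ and $G'$ have the same bigraded Hilbert function. Hence $\ker\pi_i\cap P_k\to\ker\pi'\cap P_k$ in the Grassmannian of $P_k$, for every $k\geq k_0$.

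For large $k$, this Grassmannian contains the Quot scheme of quotients of $V\otimes L^{-k_0}$ with the Hilbert polynomial of $E$. Thus $[\pi_i]\to[\pi']$ in the Quot scheme. The points $[\pi_i]$ all lie in the $H$-orbit of the quotient $\G$, and $[\pi']$ is the quotient $\G'$. Both sheaves are semistable, so Lemma \ref{lem:quot} and \eqref{eq:codim} give $\Gr(\G)\cong\Gr(\G')\cong\E_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Long-time existence is Lemma \ref{lem:exist}. Part (1) follows from Proposition \ref{prop:compact}, equation \eqref{eq:static} and Lemma \ref{lem:bounded}. Part (3) is Proposition \ref{prop:optimal}. By Proposition \ref{prop:min}, the sheaf $\G$ does not depend on the initial metric. Part (2) therefore follows from Proposition \ref{prop:identify} and the last statement of Proposition \ref{prop:polystable}, whose proof applies equally to limits of two different solutions.
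\end{proof}

\section{Examples}\label{sec:examples}

We conclude with three situations to which the theorems apply.

\subsection{Equivariant bundles}
Suppose that $E$ is $\T$-equivariant. Then $\T$ acts on the set of $\xi$-degenerations and preserves optimality, so it fixes $\lambda$. Each $M_k^{\leq p}$ is therefore spanned by eigenvectors of $D$.

For $c\in\R$, let $M_{(c)}$ be spanned by the eigenvectors $s$, with $Ds=ws$, such that $\lambda(s)\leq w+c$. These are submodules, and
\[
\gr_\lambda M=\bigoplus_c\big(M_{(c)}/M_{(<c)}\big)[c].
\]
So the corresponding subsheaves of $E$ have torsion-free quotients that are weighted semistable of slope $-c$. They form the weighted Harder--Narasimhan filtration of $E$. Theorem \ref{thm:main} identifies the limit with the double dual of the graded object of a weighted Harder--Narasimhan--Seshadri filtration, each factor being shifted to weighted degree zero.

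For $f=0$ the torus is trivial and every bundle is equivariant. We recover the theorem of \cite{DW04, Jac15, Jac16, Sib15} for polarised manifolds.

\subsection{Bundles without symmetry}
Suppose that $E$ is slope stable in the usual sense, and that $\phi_t^*E\not\cong E$ for some $t$. The unweighted flow converges to the Hermite--Einstein connection on $E$. In contrast, $\E_\infty$ carries a lift of $\xi$, so it is invariant under $\phi_t$ and cannot be isomorphic to $E$. The same holds for every positive multiple of $f$, however small.

\subsection{K\"ahler--Ricci solitons}

\begin{proof}[Proof of Corollary \ref{cor:soliton}]
Take $L=-K_X$, and suppose that $\Ric(\omega)+i\partial\db f=\omega$. Then
\[
\partial_t\omega_t=\phi_t^*(i\partial\db f)=\omega_t-\Ric(\omega_t).
\]
Put $\tau=1-e^{-t}$. The metrics $\tilde\omega_\tau=(1-\tau)\omega_t$ solve $\partial_\tau\tilde\omega=-\Ric(\tilde\omega)$ and become extinct at $\tau=1$. Equation \eqref{eq:flow} becomes
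\[
h^{-1}\partial_\tau h=-i\Lambda_{\tilde\omega_\tau}F_h ,
\]
which is the coupled Hermitian Yang--Mills flow. Rescaling by $(1-\tau)^{-1}$ and pushing forward by $\phi_t$ gives the connection $A(t)$ over $(X,\omega)$. The result now follows from Lemma \ref{lem:exist} and Theorem \ref{thm:main}.
\end{proof}

\end{document}
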